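\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\e}{\epsilon}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\ff}{{\mathfrak f}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\tj}{\tilde\jmath}
\newcommand{\cov}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

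\begin{document}

\title[Vortex dynamics with excess energy]{Vortex dynamics for the
Ginzburg-Landau-Schr\"odinger equation with excess energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Ginzburg-Landau-Schr\"odinger equation in the plane is studied as
$\e\to0$, for data with $m$ vortices of degree $\pm1$ and total degree
zero. The known derivations of the point vortex law require the energy to
exceed its least possible value by $o(1)$. We show that a fixed excess
$\gamma_0(m)>0$ is allowed, with no assumption on its form, and that
smooth sound of any energy may be added to it. The vortices follow the
point vortex system up to its first collision, with an error
$O(\e|\log\e|^{1/2})$. The proof rests on a local energy decay estimate,
which shows that the excess energy cannot be trapped between the vortices.
\end{abstract}

\maketitle

\section{Introduction}

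This paper concerns the limit $\e\to0$ in the Cauchy problem
\begin{equation}
\begin{cases}
iu^\e_t-\Delta u^\e+\e^{-2}(|u^\e|^2-1)u^\e=0,& u^\e:\R^2\times\R\to\C,\\
u^\e(\cdot,0)=\phi^\e,
\end{cases}
\tag*{$GLS_\e$}
\end{equation}
whose Hamiltonian is
\[
I^\e[u]=\int_{\R^2}E^\e(u)\,dx,\qquad
E^\e(u)=\frac12|\nabla u|^2+\frac1{4\e^2}(|u|^2-1)^2 .
\]
The data have $m$ vortices at distinct points $\alpha_i$, in the sense that
\begin{equation}\label{jac}
J\phi^\e=\det\nabla\phi^\e\to\pi\sum_{i=1}^m d_i\delta_{\alpha_i}
\ \text{ as distributions},\qquad d_i=\pm1,\quad \sum d_i=0 .
\end{equation}
This forces $I^\e[\phi^\e]\ge W_\e(\alpha)-o(1)$, where
\[
W_\e(a)=m\Big(\pi\log\frac1\e+\gamma_*\Big)+W(a),\qquad
W(a)=-\pi\sum_{i\ne j}d_id_j\log|a_i-a_j|.
\]
Here $W$ is the renormalized energy and $\gamma_*$ the core constant of
Bethuel, Brezis and H\'elein \cite{BBH}. We call
$I^\e[\phi^\e]-W_\e(\alpha)$ the excess energy.

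Colliander and Jerrard \cite{CJ}, working on the torus, proved that the
vortices move along Lipschitz paths if the excess is $O(1)$. If it is
$o(1)$, they showed that the paths solve the point vortex system. In the
plane this system reads
\begin{equation}\label{ode}
\dot b_i=\cK_i(b):=-2\sum_{j\ne i}d_j\frac{(b_i-b_j)^\perp}{|b_i-b_j|^2}.
\end{equation}
Lin and Xin \cite{LX} also derived the law, and expressed the effect of an
$O(1)$ excess through an undetermined defect measure. The plane was treated
by Bethuel, Jerrard and Smets \cite{BJS}. Quantitative estimates are due to
Jerrard and Spirn \cite{JSp}, and solutions with precise expansions to
del Pino, Juneman and Musso \cite{dPJM}. In each of these derivations of
\eqref{ode} the excess tends to zero. For damped equations that hypothesis
can be dropped \cite{KMMS}, but $GLS_\e$ conserves the energy.

We derive \eqref{ode} under the assumption
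\begin{equation}\label{excess}
\limsup_{\e\to0}\big(I^\e[\phi^\e]-W_\e(\alpha)\big)\le\gamma_0,
\end{equation}
where $\gamma_0>0$ depends only on $m$. No compactness, smoothness or
frequency localization is imposed. The excess may deform the cores, or
consist of radiation of wavelength $\e$, or of travelling waves. The latter
exist with arbitrarily small energy \cite{BGS}, so the excess need not
disperse. The data may also be multiplied by a smooth sound wave of any
energy.

The difficulty is that excess energy travels at speed about $1/\e$, and
can displace a vortex by about $\e$ at each encounter. If it bounced back
and forth between two vortices, it would change their velocities at leading
order. We show that this does not happen. The stress exerted by the excess
is almost nonnegative, so very little energy enters a sector of aperture
larger than $\pi$ behind the outermost vortex. On the other hand, a vortex
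scatters every wave into such a sector.

Section 2 fixes notation and derives the identities we need. Section 3
shows that a map with small excess is close to a product of standard
vortices. Section 4 proves the positivity of the stress. Section 5 contains
the main estimate, Theorem \ref{T.decay}, which bounds the time that the
excess energy spends near the vortices. In Section 6 we deduce our main
result, Theorem \ref{T.main}: the vortices obey \eqref{ode} for as long as
it has a solution, up to an error $O(\e|\log\e|^{1/2})$.

The result has two limitations. The constant $\gamma_0$ is found by
compactness, and we do not treat an arbitrary bounded excess. Also, the
proof uses the escape of energy to infinity, so it does not apply to the
torus of \cite{CJ}.

\section{Notation and identities}

We identify $\R^2$ with $\C$ and write $u\cdot v$ for the scalar product,
$u\times v=(iu)\cdot v$, and $x^\perp=(-x_2,x_1)$. The current is
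$j(u)=u\times\nabla u$, so that $\operatorname{curl}j(u)=2Ju$. The matrix
$(u_{x_k}\cdot u_{x_l})$ is denoted $\nabla u\otimes\nabla u$, and $E=E^1$.
Let $\eta$ be a smooth radial probability density supported in $B_1$, and
$\eta_s=s^{-2}\eta(\cdot/s)$. Let $\chi$ be a smooth radially nonincreasing
cutoff, equal to $1$ on $B_1$ and supported in $B_2$, and
$\chi_R=\chi(\cdot/R)$. Unless we say otherwise, the positive constants
$c,C$ and those implicit in $\lesssim$ depend only on $m$.

For data of finite energy, $GLS_\e$ has a unique global solution. It is
continuous in the energy space and conserves $I^\e$ \cite{Ge}. It satisfies
\begin{gather}
\partial_t|u|^2=2\dv j(u),\qquad
\partial_tj(u)=2\dv(\nabla u\otimes\nabla u)
+\nabla\Big(\frac{|u|^4-1}{2\e^2}-\frac12\Delta|u|^2\Big),\label{massmom}\\
\frac d{dt}\int\varphi\,Ju=\int\nabla\nabla^\perp\varphi:(\nabla u\otimes\nabla u),
\qquad\varphi\in C_c^\infty .\label{jacev}
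\end{gather}
These identities, and those below, are justified by mollifying in $x$,
since the nonlinear and forcing terms belong to $L^2_{loc}$.

We mostly work in the variables $(x/\e,-t/\e^2)$, in which the equation is
\begin{equation}\label{gp}
iu_t+\Delta u=(|u|^2-1)u .
\end{equation}
Let $V=f(r)e^{i\vartheta}$ be its stationary vortex of degree one. The
profile $f$ increases from $0$ to $1$, and $f=1-\frac12r^{-2}+O(r^{-4})$,
an expansion that may be differentiated \cite{CEQ}. Put
\[
\cL z=-\Delta z+(f^2-1)z+2(V\cdot z)V,\qquad
\cZ=\operatorname{span}_\R\{iV,\partial_1V,\partial_2V\}\subset\ker\cL .
\]
We write $V_i$ for $V$ or $\bar V$ according to the sign of $d_i$, and
$\cL_i,\cZ_i$ for the corresponding objects.

Consider \emph{parameters} $(a,c)$, where $|a_i-a_j|\ge N\ge100$ for
$i\neq j$, and $|c_i|=1$. Given $u$, define $U$, $v_i$ and $\psi$ by
\begin{gather*}
U=\prod_iV_i(\cdot-a_i),\qquad
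u=c_i\,(V_i+v_i)(\cdot-a_i)\prod_{j\ne i}V_j(\cdot-a_j)\ \text{ on }B_{N/2}(a_i),\\
\psi=\Big(1-\sum_i\chi(\cdot-a_i)\Big)\frac uU+\sum_ic_i\,\chi(\cdot-a_i).
\end{gather*}
Thus $\psi$ is the quotient $u/U$ with the cores filled in. We set
\begin{gather*}
\sigma=|\psi|^2-1,\qquad j=j(\psi),\qquad
\mu=N^{-1}+\sum_i\|v_i\|_{H^1(B_3)},\\
r_i=1+|x-a_i|,\qquad r_*=\min_i r_i,\qquad
A=\sum_id_i\big(1-\chi(x-a_i)\big)\frac{(x-a_i)^\perp}{|x-a_i|^2}.
\end{gather*}
Note that $\dv A=0$. The local size of $\psi$ is measured by
\[
h(x)=\int_{B_4(x)}E(\psi),\qquad h_D(x)=\int_{B_4(x)}|\nabla\psi|^2,\qquad
\lambda(x)=\inf_{|z|=1}\|\psi-z\|_{L^8(B_4(x))},
\]
and errors are measured by
\[
g=(r_*^{-1}+\mu)h^{1/2}+\mu r_*^{-1},\qquad
\ff=\sum_ir_i^{-2}(h+\mu h^{1/2}).
\]
The notation $q=\cO(k)$ means that $\|q\|_{L^1(B_1(x))}\lesssim k(x)$ for
every $x$.

For the rest of this section, $\mu$ and $\sup h$ are small. Then
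$\lambda\lesssim h^{1/2}$ and $|\eta*\psi|$ is close to $1$, so we may write
\[
\eta*\psi=\varrho e^{i\theta},\qquad \psi=e^{i\theta}(1+w),\qquad
w=w_1+iw_2,\qquad \xi=e^{-i\theta}\nabla\psi=\nabla w+i(1+w)\nabla\theta,
\]
with $\theta$ real and smooth in $x$ on $\R^2$. On $B_2(x)$, the spatial
derivatives of $\theta$ and $\varrho$ are bounded by
$C\min(\lambda,h_D^{1/2})$, and
$\|w\|_{L^8}+\|\sigma\|_{L^4}\lesssim\lambda$,
$\|\nabla w\|_{L^2}+\|\nabla\sigma\|_{L^{8/5}}\lesssim h_D^{1/2}$. Moreover
\begin{equation}\label{pdef}
j=\nabla(\theta+w_2)+p,\qquad p:=\sigma\nabla\theta+w\times\nabla w=\cO(h).
\end{equation}
Outside the cores $j(u)=|U|^2j+(1+\sigma)j(U)$. Hence
\[
j(u)-\nabla(\theta+w_2)-\sum_i d_i\frac{(x-a_i)^\perp}{|x-a_i|^2}
=\cO(h+r_*^{-1}h^{1/2}+r_*^{-3}).
\]
If $\varphi$ is supported in a disc of radius $R\ge5$, and $\cE$ is the
integral of $E(\psi)$ over the doubled disc, it follows that
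\begin{equation}\label{jacest}
\Big|\int\varphi\,Ju-\pi\sum d_i\varphi(a_i)\Big|\lesssim
\|\nabla\varphi\|_\infty\big(1+\cE+(\cE\log R)^{1/2}\big).
\end{equation}

We call the parameters \emph{adapted} if $\int\chi\,v_i\cdot Z=0$ for all
$Z\in\cZ_i$ and all $i$. By the implicit function theorem there are locally
unique adapted parameters within distance $O(\mu)$ of any given ones.
Passing to them multiplies $\mu$ and the energies of $\psi$ by at most $C$,
and adds at most $C\mu^2$ to the latter. These orthogonality conditions, and
a splitting like \eqref{pdef}, were used for one vortex by Gravejat, Pacherie
and Smets \cite{GPS}.

\begin{lemma}\label{L.eq}
Let $u$ solve \eqref{gp}, with continuous adapted parameters. Then the
parameters are $C^1$, and $|\dot a|+|\dot c|\lesssim\mu$. If $3\le K\le N/4$
and $\|v_i\|_{H^1(B_K)}\le1$, then
\begin{equation}\label{veq}
\|i\partial_tv_i-\cL_iv_i-iZ_i\|_{L^2(B_K)}\le
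C_K\big((\mu+\|v_i\|_{H^1(B_K)})\|v_i\|_{H^1(B_K)}+N^{-1}\big),
\end{equation}
where $Z_i(t)\in\cZ_i$ has size $O(\mu)$. Moreover
\begin{gather}
i\psi_t+\Delta\psi-\sigma\psi=F:=-2iA\cdot\nabla\psi+B\psi+F_0,\label{psieq}\\
|B|+r_*|\nabla B|\lesssim\mu r_*^{-1},\qquad
\|F_0\|_{L^2(B_2(x))}\lesssim r_*^{-2}h^{1/2}+\mu r_*^{-3},\notag
\end{gather}
with $B$ real. In coordinates centered at $a_i(t)$ the same holds with
$A-\frac12\dot a_i$ in place of $A$. In either frame
$\|F\|_{L^2(B_2(x))}\lesssim g(x)$.
\end{lemma}

\begin{proof}
On $B_K(a_i)$ the product of the other vortices has modulus $1+O(N^{-2})$,
spatial derivatives $O(N^{-1})$, and time derivative $O(|\dot a|/N)$.
Substitution in \eqref{gp} gives the equation for $v_i$, with
$Z_i=\dot a_i\cdot\nabla V_i-(\dot c_i/c_i)V_i$. Differentiating the
orthogonality conditions gives a linear system for the $Z_i$. Its matrix is
an invertible Gram matrix plus $O(\mu)$, and its right side is $O(\mu)$.
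This proves the first assertions.

Outside the cores,
\[
i\psi_t+\Delta\psi-|U|^2\sigma\psi=-2\frac{\nabla U}U\cdot\nabla\psi-\mathcal R\psi,
\]
where $\nabla U/U=iA+O(r_*^{-3})$ and, with $V_i$ evaluated at $x-a_i$,
\[
\mathcal R=-i\sum_i\dot a_i\cdot\frac{\nabla V_i}{V_i}
+\sum_{i\ne j}\sum_k\frac{\partial_kV_i\,\partial_kV_j}{V_iV_j}
+\sum_i(|V_i|^2-1)-(|U|^2-1).
\]
The imaginary part of $\mathcal R$ is $O(\mu r_*^{-3})$. For $B$ we take
$-\re\mathcal R$, cut off near the cores. In the cores we have
$\psi=c_i(1+(1-\chi)v_i/V_i)(\cdot-a_i)$, and \eqref{veq} shows that $F_0$
is $O(\mu)$ in $L^2$ there.
\end{proof}

\begin{lemma}\label{L.id}
In either frame of Lemma \ref{L.eq},
\begin{gather}
\sigma_t+2\dv(j+\sigma A)=2\psi\times F_0,\label{mass}\\
\theta_t+\sigma=\dv q+q',\label{bern}
\end{gather}
where $\|q\|_{L^4}+\|\dv q\|_{L^4}\lesssim h_D^{1/2}$ and
$\|q'\|_{L^\infty}\lesssim h_D+g$ on $B_1(x)$. There is a function
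$\cC=\cO(\lambda h_D)$ such that
\begin{equation}\label{mom}
p_t+2\dv(\xi\otimes\xi)-\nabla\big(j\cdot\nabla\theta+\tfrac12\sigma\theta_t+\cC\big)
=\nabla\dv\cO(h)+\dv\cO(gh^{1/2})+\cO(\ff).
\end{equation}
\end{lemma}

\begin{proof}
Equation \eqref{mass} is immediate from \eqref{psieq}. Convolving
\eqref{psieq} with $\eta$ gives
\[
\theta_t=\varrho^{-1}\Delta\varrho-|\nabla\theta|^2
-\varrho^{-2}(\eta*\psi)\cdot\eta*(\sigma\psi+F).
\]
Since $\eta*(\sigma\psi)=(\eta*\sigma)(\eta*\psi)+O(h_D)$, we obtain
\eqref{bern} with $q=\nabla\log\varrho+k*\sigma$. Here $k$ is the compactly
supported radial vector field with $\dv k=\delta_0-\eta$. It is integrable
and has mean zero.

Next, $\psi\times\psi_t=(\theta+w_2)_t+\sigma\theta_t+w\times w_t$ and
$j_t-\nabla(\psi\times\psi_t)=2(i\psi_t)\cdot\nabla\psi$. Therefore
\[
p_t+2\dv(\xi\otimes\xi)-\nabla L=2F\cdot\nabla\psi,\qquad
L=|\nabla\psi|^2+\tfrac12\sigma^2+\sigma\theta_t+w\times w_t .
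\]
The $k$th component of the right side is
\[
-2\sum_lA_l(\partial_lp_k-\partial_kp_l)+\partial_k(B\sigma)-\sigma\partial_kB
+2F_0\cdot\partial_k\psi,
\]
which has the form $\dv\cO(gh^{1/2})+\cO(\ff)$. To compute $L$ we use
\[
iw_t=(\theta_t+\sigma+|\nabla\theta|^2-i\Delta\theta)(1+w)-\Delta w
-2i\nabla\theta\cdot\nabla w+e^{-i\theta}F
\]
and $w\cdot(1+w)=\frac12(\sigma+|w|^2)$. Modulo
$\dv\cO(h)+\cO(\lambda h_D+gh^{1/2})$ we find
\begin{align*}
w\times w_t=-w\cdot(iw_t)&\equiv-\tfrac12(\sigma+|w|^2)(\theta_t+\sigma)
-|\nabla w|^2-\nabla w_2\cdot\nabla\theta,\\
|\nabla\psi|^2&\equiv|\nabla w|^2+2\nabla w_2\cdot\nabla\theta+|\nabla\theta|^2 .
\end{align*}
By \eqref{bern}, $|w|^2(\theta_t+\sigma)\equiv-q\cdot\nabla|w|^2\equiv0$.
Also $p\cdot\nabla\theta\equiv0$. Hence
$L\equiv j\cdot\nabla\theta+\frac12\sigma\theta_t$.
\end{proof}

\section{Structure of maps with small excess}

We rely on the following known facts.

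\begin{enumerate}
\item[(K1)] If $v^\e$ satisfies \eqref{jac}, then
$\liminf(I^\e[v^\e]-W_\e(\alpha))\ge0$.
\item[(K2)] The map $\prod V_i((\cdot-a_i)/\e)$ has energy $W_\e(a)+o(1)$,
locally uniformly in the configuration $a$ \cite{BJS}.
\item[(K3)] A map on $\R^2$ that minimizes $\int E$ under compactly supported
perturbations is a constant of modulus one, or equals $V$ or $\bar V$ up to
a translation and a constant phase \cite{Mi,Sa}.
\item[(K4)] The quadratic form of $\cL$ is nonnegative on the space of $z$ with
$\int|\nabla z|^2+(1-f^2)|z|^2+(V\cdot z)^2<\infty$. Its kernel there is
spanned by $\partial_1V$ and $\partial_2V$ \cite{dPFK}.
\end{enumerate}

The bound (K1) is usually stated in a bounded domain, so we recall how it
extends to the plane. We may assume that the excess is bounded above. Then
the Jacobians converge locally in the dual of $W_0^{1,\infty}$ \cite{JSo},
and each small disc $B_r(\alpha_i)$ carries energy at least
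$\pi\log(r/\e)+\gamma_*-o(1)$ \cite{AP}. Away from the $\alpha_i$ the energy
is thus bounded. A subsequence converges weakly there to
$e^{i\varphi}\prod((x-\alpha_i)/|x-\alpha_i|)^{d_i}$ for some real $\varphi$.
Outside the discs this map has Dirichlet energy at least
$m\pi\log(1/r)+W(\alpha)-O(r)$. Now let $r\to0$.

Given parameters $(a,c)$ for $u$, put
$\cD^2=\sum\|v_i\|^2_{H^1(B_3)}+\int E(\psi)$.

\begin{theorem}\label{T.struct}
For every small $\delta>0$ there is $\gamma_1=\gamma_1(m,\delta)>0$ with the
following property. Suppose that $v^\e$ satisfies \eqref{jac} and
$\limsup(I^\e[v^\e]-W_\e(\alpha))\le\gamma_1$. Then, for all small $\e$, the
map $u=v^\e(\e\,\cdot)$ has parameters with $\cD\le\delta$, and
$\e a_i\to\alpha_i$.
\end{theorem}

\begin{proof}
1. Consider a family with limiting excess at most $\gamma\in(0,1]$. Replace
$u$, in a disc of radius $\e^{-1/2}$, by a map with the same boundary values
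and less energy. This changes $Jv^\e$ by a function of mean zero and $L^1$
norm $O(|\log\e|)$, supported in a disc of radius $\e^{1/2}$. So \eqref{jac}
is preserved. By (K1), for small $\e$ no such replacement lowers the energy
by more than $2\gamma$.

Let $y(r)$ be the energy of $u$ in $B_r(x)$. Cutting $u$ off to zero inside
$B_r(x)$ gives $y(r)\le Cr^2+C(y(r+1)-y(r))$ for $1\le r\le\e^{-1/2}-1$.
Since $y\lesssim|\log\e|$, iteration gives $y(1)\lesssim1$ uniformly in $x$.

Call a disc of radius $K$ a core if $u$ is sufficiently close in $H^1$ there
to a vortex of (K3) with the same center. Its energy is at least
$\pi\log K-C$. Multiply $u$ there by $K^{-1}$ times the distance to the
center. The integral of $E^K$ over the disc becomes at most $C$, and
$E^K\le E$ elsewhere. If there were $m+1$ disjoint cores along a sequence
$\e\to0$, then (K1) with parameter $K\e$ would give
$(m+1)(\pi\log K-C)\le m\pi\log K+1$. So for a suitable $K=K(m)$ and all
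small $\e$, there are at most $m$ disjoint cores.

2. By \eqref{jacest} it suffices to find parameters with $\cD\le\delta$ and
with $\e a$ in a small neighborhood of $\alpha$. Suppose that this fails for
a family with $\gamma=1/n$, for every $n$. From the $n$th family choose an
offending map $u_n$, with $\e_n$ so small that Step 1 applies and the errors
below that vanish with $\e$ are at most $1/n$.

Any sequence of translates of $u_n$ has a subsequence converging weakly in
$H^1_{loc}$. Glue a competitor for the limit to $u_n$ across an annulus of
small energy. Step 1 then shows that the convergence is strong and that the
limit is a local minimizer. By (K3) and Step 1, along a subsequence there are
$l\le m$ mutually diverging points $a_i$ around which $u_n$ converges to a
vortex, while all limits around points diverging from them are constants.
Form $\psi$ from these $l$ vortices. Then $\mu\to0$ and $\sup h\to0$.

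In \eqref{jacest} with $R$ of order $1/\e_n$ we have $\cE=O(|\log\e_n|)$.
Comparison with \eqref{jac} shows that $l=m$, that the degrees are the $d_i$,
and that $\e_na_i$ is as close to $\alpha_i$ as we wish. By (K2),
$\limsup\int(E(u_n)-E(U))\le0$.

3. Let $K$ now be any large number, and $\Omega=\R^2\setminus\bigcup B_K(a_i)$.
On $\Omega$,
\[
E(u_n)-E(U)=\tfrac12|U|^2|\nabla\psi|^2+\tfrac14|U|^4\sigma^2+A\cdot j
+\cO(r_*^{-2}h^{1/2}).
\]
The integrals of $E(u_n)-E(U)$ and of $E(\psi)$ over the discs tend to zero.
Since $\sum d_i=0$, the divergence free field $A$ lies in $L^2$, and
$\cE=\int E(\psi)$ is finite. Thus $\int_{\R^2}A\cdot\nabla(\theta+w_2)=0$,
and \eqref{pdef} gives $|\int_\Omega A\cdot j|\lesssim\cE/K+o(1)$. Altogether
$\cE\lesssim K^{-1}(\cE+\cE^{1/2})+o(1)$. Hence $\cE\to0$, which is a
contradiction.
\end{proof}

\section{Stress and positivity}

In this section $u$ solves \eqref{gp} on $[-T,T]$, where $1\le T\le N^2$,
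and has continuous adapted parameters. We assume that $\delta_0$ is small,
that $\Gamma\ge1$, and that for all $x$, $R$ and $t$
\begin{equation}\label{hyp}
\mu\le\delta_0,\qquad h\le\delta_0^2,\qquad
\int_{B_R(x)}E(\psi)\le\min\{\Gamma,\log(2+R)\}.
\end{equation}
Fix a cutoff $0\le\zeta(t)\le1$, supported in $[-T,T]$ and equal to $1$ on
$[-T/2,T/2]$, with $|(\zeta^{1/2})'|\lesssim1/T$. We write $\iint q$ for
$\int\!\int\zeta q\,dx\,dt$. The quantity we wish to bound is
\[
M=\int\zeta\mu^2\,dt+\max_i\,\sup_{R\ge1}\frac1R\iint_{B_R(a_i(t))}h .
\]
Clearly $M\lesssim\Gamma T$. We assume $M\ge\Gamma$, and we use coordinates
centered at one of the $a_i(t)$. For $R\ge2$ put
\[
\omega_R=(1+|x|/R)^{-4},\qquad \|q\|_{s,R}^s=\iint|q|^s\omega_R .
\]
Summation over dyadic annuli and the Cauchy-Schwarz inequality give
\begin{gather}
\|h\|_{1,R}\lesssim RM,\qquad \|g\|_{2,R}^2\lesssim M\log R,\qquad
\int|\zeta'|\int h\,\omega_R\,dx\,dt\lesssim(\Gamma MR/T)^{1/2},\label{basic}\\
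\iint_{\{r_j\ge\rho\}}r_j^{-2}(h+\mu h^{1/2})\lesssim\rho^{-1/2}M
\qquad(\rho\ge1).\label{force}
\end{gather}

Waves of length comparable to $R$ do not exert a nonnegative stress at scale
$R$. We remove them by coarse graining, as in \cite{CET}. For $\ell\ge2$ let
$G_\ell$ be the Gaussian of variance $\ell^2$, and put
\[
q_\ell=G_\ell*q,\qquad \cov q{q'}=(qq')_\ell-q_\ell q'_\ell,\qquad
\bar k=\ell^{-2}e^{-|\cdot|/\ell}*k\quad(k\ge0).
\]
If $q=\cO(k)$, then $|\nabla^nq_\ell|\lesssim\ell^{-n}\bar k$ for $n\le3$. By
\eqref{hyp}, $\bar h\lesssim\ell^{-2}\log\ell$. Define
\[
\Pi_\ell=2\big((\xi\otimes\xi)_\ell-\xi_\ell\otimes\xi_\ell\big)-\cC_\ell I,\qquad
\cV_\ell=(|\xi|^2)_\ell-|\xi_\ell|^2 .
\]
Jensen's inequality shows that, as symmetric matrices,
\begin{equation}\label{mono}
\Pi_{\ell'}\ge G_s*\Pi_\ell\qquad\text{if }\ell'^2=\ell^2+s^2 .
\end{equation}

\begin{proposition}\label{P.bal}
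There is a balance law
\begin{equation}\label{bal}
\varpi_t+\dv\Pi_\ell=\tfrac12\nabla\Delta\cov\theta\theta+\dv\fg+G_\ell*\cO(\ff)+\ff',
\end{equation}
in which $|\varpi|+|\Pi_\ell|+\ell^{-2}\cov\theta\theta\lesssim\bar h$ and,
for $\ell\le R\le\ell^2$,
\[
\|\fg\|_{1,R}\lesssim R^{2/3}M,\qquad
\|\ff'\|_{1,R}\lesssim\ell^{-1}(R\log R)^{1/2}M .
\]
Suppose in particular that $\ell\le\rho\le R\le\ell^{3/2}$, and that the vector
field $X$ is supported in $B_{2R}$ with $|\nabla^nX|\lesssim(\rho+|x|)^{-n}$ for
$0\le n\le3$. Then
\begin{equation}\label{flux}
\Big|\iint\Pi_\ell:\nabla X\Big|\lesssim
\Big(\ell^{-1/5}+\frac{\ell^2}{\rho^2}\Big)M
+\Big(\frac{\Gamma MR}T\Big)^{1/2}+\iint\ff\,|X| .
\end{equation}
\end{proposition}

\begin{proof}
1. On a unit square, the $L^{3/2}$ norm of $\psi\times F_0$ is at most
$C(r_*^{-2}h^{1/2}+\mu r_*^{-3})$. Convolving this piece with $x/(2\pi|x|^2)$
expresses it as the divergence of a field whose $L^2(\omega_Rdx)$ norm is
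larger by at most $C(\log R)^{1/2}$. The sum of the bounds over all squares is
at most $C(\int r_*^{-3/2}h)^{1/2}+C\mu$. So \eqref{mass} takes the form
\begin{equation}\label{cont}
\sigma_t+2\dv(j+\tj)=0,\qquad \|\tj\|_{2,R}^2\lesssim M\log R
\quad\text{for all }R\ge2 .
\end{equation}

2. Put $s_0=\partial_t\theta_\ell+\sigma_\ell$ and
$s_1=\partial_t\sigma_\ell+2\Delta\theta_\ell=-2\dv(\nabla w_2+p+\tj)_\ell$.
By \eqref{bern}, \eqref{basic}, \eqref{cont} and $R\le\ell^2$, each of
\[
s_0,\quad \ell\nabla s_0,\quad \ell s_1,\quad j_\ell-\nabla\theta_\ell,\quad
\xi_\ell-i\nabla\theta_\ell
\]
has $\|\cdot\|_{2,R}^2\lesssim M\log R$. Direct calculation gives
\begin{equation}\label{low}
\partial_t(\sigma_\ell\nabla\theta_\ell)+2\dv(\nabla\theta_\ell\otimes\nabla\theta_\ell)
-\nabla\big(|\nabla\theta_\ell|^2-\tfrac12\sigma_\ell^2\big)
=s_1\nabla\theta_\ell+\sigma_\ell\nabla s_0=:-\ff'.
\end{equation}
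Up to terms admissible in $\fg$, we may replace
$\nabla\theta_\ell\otimes\nabla\theta_\ell$ here by $\xi_\ell\otimes\xi_\ell$,
and $|\nabla\theta_\ell|^2-\frac12\sigma_\ell^2$ by
$j_\ell\cdot\nabla\theta_\ell+\frac12\sigma_\ell\partial_t\theta_\ell$.

3. By \eqref{cont} and \eqref{pdef},
\begin{gather}
\cov j{\nabla\theta}+\tfrac12\cov\sigma{\theta_t}
=\tfrac12\partial_t\cov\sigma\theta+\tfrac12\Delta\cov\theta\theta+\fg_0,\label{null}\\
\fg_0=\dv\cov{\nabla w_2+p+\tj}\theta-\cov\tj{\nabla\theta}.\notag
\end{gather}
We have $\cov q\theta(x)=\int G_\ell(x-y)q(y)(\theta(y)-\theta_\ell(x))\,dy$.
So for $q=\cO(k)$ the Poincar\'e inequality gives
\[
|\cov q\theta|+\ell|\nabla\cov q\theta|+\ell^2|\nabla^2\cov q\theta|
\lesssim\ell\,\big(\overline{k^2}\;\overline{h_D}\big)^{1/2},
\qquad \cov\theta\theta\lesssim\ell^2\,\overline{h_D}.
\]
This handles the terms with $\tj$. It also gives
$|\dv\cov{\nabla w_2}\theta|\lesssim\bar h/\ell$, because
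$\cov{\nabla w_2}\theta=\nabla\cov{w_2}\theta-\cov{w_2}{\nabla\theta}$.
Comparing averages on dyadic discs and using \eqref{hyp}, we get
$|\theta(y)-\theta(y')|\lesssim\log^{3/2}(2+|y-y'|)$. Hence
$|\dv\cov p\theta|\lesssim\ell^{-1}(\log\ell)^2\,\bar h$, and
$\|\fg_0\|_{1,R}\lesssim R^{2/3}M$.

Convolve \eqref{mom} with $G_\ell$, subtract \eqref{low}, and insert
\eqref{null}. This gives \eqref{bal} with
$\varpi=p_\ell-\sigma_\ell\nabla\theta_\ell-\frac12\nabla\cov\sigma\theta$.
For \eqref{flux}, test \eqref{bal} with $\zeta X$, sum over dyadic annuli,
and use $|G_\ell*X-X|\lesssim\ell^2/\rho^2$.
\end{proof}

The cubic term $\cC$ has no sign. The bound $|\cC_\ell|\lesssim\delta_0\bar h$
would lose a factor $\delta_0$ on each of an unbounded number of scales. The
next result replaces this loss by a summable one. Let $\beta=1/300$.

\begin{proposition}\label{P.pos}
Let $R^{1/2+\beta}\le\ell\le R\le T$. Let $Y(x)$ be a symmetric matrix field
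and $y(x)$ a function, both supported in $B_{4R}$, with $Y\ge yI\ge0$ and
$|\nabla^n(Y,y)|\lesssim R^{-n}$ for $0\le n\le2$. Then
\[
\iint\Pi_\ell:Y\ge\iint y\,\cV_\ell-C\Big(R^{-c}+\frac{\ell^2}{R^2}\Big)RM .
\]
\end{proposition}

\begin{proof}
1. We may take $R$ large. In the integral defining $\cC_\ell(x)$, use
\[
h_D(x')\lesssim\int_{B_4(x')}|\xi-\xi_\ell(x)|^2+|\xi_\ell(x)|^2 .
\]
Shifting the Gaussian by a bounded amount costs $C\bar h/\ell$. So
$|\cC_\ell|\lesssim\delta_0\cV_\ell+\bar h/\ell+\bar h^{3/2}$, and for small
$\delta_0$
\begin{equation}\label{trace}
\tr\Pi_\ell\ge\cV_\ell-C\ell^{-1/2}\bar h .
\end{equation}
Writing $Y=yI+(Y-yI)$, we are reduced to the case $y=0$. By \eqref{mono} we
may also assume $\ell=R^{1/2+\beta}$, at the price of the error
$C(\ell/R)^2RM$ in the statement.

2. Put $\ell_1=R^{1/2+2\beta}$ and
$\Pi'=\eta_{\ell_1}*(\Pi_\ell+C_1R^{-\beta}\bar hI)$, with $C_1$ large. Then
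$\tr\Pi'\ge0$ by \eqref{trace}. The tail of $G_\ell$ beyond $\ell_1$ is
negligible, so $\Pi'(x,t)\ge0$ whenever $\lambda(\cdot,t)\le R^{-\beta}$ on
$B_{2\ell_1}(x)$.

Let $\eta^0$ be a smooth probability density supported in $[-1,1]$. For
$s\in\R$ put
\[
\zeta_s(t)=\zeta(t)R^{-1}\eta^0((t-s)/R),\qquad \tau_s(x)=\int\zeta_s\Pi'\,dt .
\]
Then $\tr\tau_s\ge0$. By Lemma \ref{L.bad} below, $\tau_s\ge0$ in $B_{9R}$
outside a set of measure $CR^{11/12}\ell_1^2$. With $r=R^{1-\beta}$, this
measure is at most $R^{-2\beta}r^2$.

After convolution with $\eta_{\ell_1}$, the term $\Delta\cov\theta\theta$ in
\eqref{bal} has norm at most $C(\ell/\ell_1)^2RM$. So \eqref{bal},
\eqref{basic} and \eqref{force} give $\dv\tau_s=F_{1,s}+\dv F_{2,s}$, where
\[
\int\|\tau_s\|\,ds\lesssim RM,\qquad \int\|F_{1,s}\|\,ds\lesssim M,\qquad
\int\|F_{2,s}\|\,ds\lesssim R^{1-\beta}M ,
\]
all norms being in $L^1(B_{9R})$.

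3. For $x\in B_{4R}$, now with norms in $L^1(B_{2r}(x))$, put
\[
m_1=r\|F_{1,s}\|+\|F_{2,s}\|+R^{-\beta}\|\tau_s\|,\qquad m_0=\|\tau_s\|+m_1 .
\]
Lemma \ref{L.abp} below, rescaled, gives
$(\eta_r*\tau_s)(x)\ge-Cr^{-2}m_0^{7/8}m_1^{1/8}I$. Contract with $Y(x)$,
integrate in $x$ and $s$, and use H\"older's inequality. We find
\[
\iint(\eta_r*\Pi'):Y\ge-CR^{1-\beta/8}M .
\]
By the smoothness of $Y$, the left side differs from $\iint\Pi_\ell:Y$ by
$O(R^{1-\beta}M)$.
\end{proof}

It remains to prove the two lemmas. The first is a quantitative form of the
fact that a viscosity solution of $\nabla^2\Phi\ge0$ is convex \cite{ALL}. Its
proof uses the contact set argument of Alexandrov and Jensen \cite{Je}. The use
of weak $L^1$ bounds for the errors is borrowed from \cite{DPR}.

\begin{lemma}\label{L.abp}
Let $\tau$ be a smooth symmetric matrix field on $B_2$, with
$\|\tau\|_{L^1}\le1$ and $\tr\tau\ge0$. Suppose that $\tau\ge0$ outside a set of
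measure at most $\delta\le1$, and that $\dv\tau=F_1+\dv F_2$ with $F_1,F_2$
smooth and $\|F_1\|_{L^1}+\|F_2\|_{L^1}\le\delta$. Then
$\int\eta\,\tau\ge-C\delta^{1/8}I$.
\end{lemma}

\begin{proof}
1. We may take $\delta$ small. Let $\tilde\chi$ be a cutoff supported in $B_2$
and equal to $1$ on $B_{7/4}$. Let $\Phi_0$ be the logarithmic potential of
$\tilde\chi\tr\tau$. The field $\tilde\chi\tau-\cof\nabla^2\Phi_0$ is symmetric
and traceless, vanishes at infinity, and has divergence
\[
\tilde\chi F_1+\dv(\tilde\chi F_2)+(\tau-F_2)\nabla\tilde\chi .
\]
On symmetric traceless fields, the divergence is the Cauchy-Riemann operator.
We invert it by the Cauchy transform. By the Calder\'on-Zygmund theorem, the
first two terms give a field $\tau_1$ of size $O(\delta)$ in weak $L^1(B_2)$.
By duality, $|\int\eta\,\tau_1|\lesssim\delta$. In $B_{7/4}$ the last term gives
$\cof\nabla^2\Phi_1$, with $\Phi_1$ harmonic and bounded in $C^2(B_{3/2})$.

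So $\Phi=\Phi_0+\Phi_1$ satisfies $\cof\nabla^2\Phi=\tau-\tau_1$ and
$\Delta\Phi\ge0$ in $B_{3/2}$. Also $\nabla^2\Phi\ge-\delta^{1/2}I$ there,
outside a set $\mathcal B$ of measure $C\delta^{1/2}$.

2. For small $s$ and $x\in B_{5/4}$ let
\[
\Phi^s(x)=\max_{|y|\le3/2}\Big(\Phi(y)-\frac{|x-y|^2}{2s}\Big).
\]
We have $\Phi\le C$, and the mean of $\Phi$ on $B_{\sqrt s}(x)$ is at least
$-C|\log s|$. Hence every maximizer satisfies $|x-y|\le s^{1/3}$. Since
$\tr\tau\ge0$ and
$\int_{B_1}\log(1+s^{1/3}/|x-x'|)\,dx\lesssim s^{1/3}$ for every $x'$, we get
$\|\Phi^s-\Phi\|_{L^1(B_1)}\lesssim s^{1/3}$.

At a maximizer, $x=y-s\nabla\Phi(y)$. The matrix $I-s\nabla^2\Phi(y)$ is
nonnegative with trace at most $2$, so its determinant is at most $1$. By the
area formula, the points $x$ with a maximizer in $\mathcal B$ form a set of
measure at most $|\mathcal B|$. At almost every other point,
$\nabla^2\Phi^s(x)\ge\nabla^2\Phi(y)\ge-\delta^{1/2}I$. Finally,
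$\Phi^s+|x|^2/2s$ is convex. Therefore
\[
\int\eta\,\nabla^2\Phi\ge-C(s^{1/3}+\delta^{1/2}/s)I .
\]
Take $s=\delta^{3/8}$.
\end{proof}

The second lemma says that the set of large amplitude moves slowly. We use an
almost conserved energy, in the spirit of \cite{CKSTT}, and Strichartz estimates
on short intervals, as in \cite{BGT}.

\begin{lemma}\label{L.bad}
Let $R$ be large, and let $I\subset[-T,T]$ be an interval of length at most $2R$.
The set of $x\in B_{10R}$ such that $\lambda(x,t)>R^{-\beta}$ for some $t\in I$ is
covered by $CR^{11/12}$ discs of radius $R^{1/2}$.
\end{lemma}

\begin{proof}
1. Put $\rho=R^{1/2}$ and $\Lambda=R^{1/3}$. Cover $I$ by $CR^{9/10}$ subintervals
of $[-T,T]$, of length between $1$ and $R^{1/10}$. Consider one of them, with left
endpoint $t_0$. Call a point $y\in\rho\mathbb Z^2\cap B_{11R}$ bad if
\[
\int_{B_{8\rho}(y)}(h+r_*^{-2})>R^{-1/100}\qquad\text{at time }t_0 .
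\]
By \eqref{hyp} there are at most $CR^{1/100}\log R$ bad points. It thus suffices
to show that $\lambda\lesssim R^{-1/200}$ on $B_\rho(y)$, throughout the
subinterval, when $y$ is not bad.

The vortices move by $O(R^{1/10})$, so we may use fixed coordinates and enlarge
the disc to $B_{2\rho}(y)$. On $B_{6\rho}(y)$ we have $r_*\ge\rho$. The energy of
$u$ there is $O(\log R)$ at all times and $O(R^{-1/100})$ at time $t_0$. It is
$O(1)$ on every unit square.

2. Let $Q\subset B_{5\rho}(y)$ be a unit square, and let $\cE_Q(t)$ be the energy
of $u$ in $5Q$. Let $z$ be the product of a cutoff, equal to $1$ on $3Q$ and
supported in $5Q$, with the difference between $u$ and a smooth average of $u$
over $Q$. Then
\[
\|z\|_{H^1}+\|iz_t+\Delta z\|_{L^2}\lesssim\cE_Q^{1/2}.
\]
Let $z_\nu$ be the Littlewood-Paley piece of $z$ at frequency $\nu\ge1$. On a time
interval $I'$ of length about $1/\nu$, the $L^3_tL^6_x$ Strichartz estimate gives
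\[
\|z_\nu\|_{L^2(I';L^6)}\lesssim\nu^{-1/6}\|z_\nu\|_{L^3(I';L^6)}
\lesssim\nu^{-2/3}\Big(\int_{I'}\cE_Q\,dt\Big)^{1/2}.
\]
Summing over $I'$ and then over $\nu$, we find for $|x'|\le2/\Lambda$ that
\begin{equation}\label{strich}
\int\|u(\cdot+x')-u\|^2_{L^6(2Q)}\,dt\lesssim\Lambda^{-4/3}\int\cE_Q\,dt ,
\end{equation}
the integrals being over the whole subinterval.

3. The map $v=\eta_{1/\Lambda}*u$ solves \eqref{gp} with the source
$S=\eta_{1/\Lambda}*((|u|^2-1)u)-(|v|^2-1)v$ added to the right side. Hence
\[
\partial_tE(v)=\dv(v_t\cdot\nabla v)-v_t\cdot S,\qquad
\|v_t\|_{L^2(Q)}\lesssim\Lambda\cE_Q^{1/2}.
\]
In the Taylor expansion of $S(x)$ about $v(x)$ the linear term vanishes. So
\eqref{strich} gives
$\int\|S\|_{L^2(Q)}dt\lesssim\Lambda^{-4/3}\int\cE_Q\,dt$. Integrate the energy
identity against a cutoff equal to $1$ on $B_{3\rho}(y)$ and supported in
$B_{4\rho}(y)$. At all times in the subinterval,
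\[
\int_{B_{3\rho}(y)}E(v)\lesssim R^{-1/100}
+R^{1/10}(\Lambda/\rho+\Lambda^{-1/3})\log R\lesssim R^{-1/100}.
\]
On discs of radius $4$ in $B_{3\rho}(y)$ we have
$\|u-v\|_{L^8}\lesssim\Lambda^{-1/4}$, and $U$ is within $C/\rho$ of a constant
of modulus one. Thus $\lambda\lesssim R^{-1/200}$.
\end{proof}

\section{Local energy decay}

\begin{theorem}\label{T.decay}
There are $\delta_0>0$ and $C$, depending only on $m$, with the following
property. Let $u$ solve \eqref{gp} on $[-T,T]$, where $1\le T\le N^2$, with
continuous adapted parameters satisfying \eqref{hyp}. Suppose that there is an
arc $\cJ\subset S^1$ of length $\pi/m^2$ such that
\begin{equation}\label{order}
\nu\cdot a_1(t)\le\dots\le\nu\cdot a_m(t)\qquad(\nu\in\cJ,\ |t|\le T).
\end{equation}
Then $M\le C\Gamma$.
\end{theorem}

\begin{proof}
1. Suppose not. Then there is a sequence of solutions with $\delta_0\to0$ and
$M/\Gamma\to\infty$, and hence $N,T\to\infty$. The symbol $o(\cdot)$ refers to
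this sequence. We may assume that $\cJ$ and the degrees are fixed. Call the
$j$th vortex \emph{quiet} if
\[
\int\zeta\|v_j\|^2_{H^1(B_K)}\,dt=o(M)\qquad\text{for every }K .
\]
By \eqref{force}, a quiet vortex contributes $o(M)$ to $\iint\ff$. In Steps 2 to 4
we assume that all vortices with $j>i$ are quiet, and we show that the $i$th is
quiet. We center the coordinates at $a_i(t)$. After a reflection we may take
$d_i=1$.

Let $\cS$ be the sector of directions within $\pi/2+|\cJ|/4$ of the midpoint of
$\cJ$, and let $\cS_\rho=\cS\cap\{\rho\le|x|\le2\rho\}$. Put
$s_*=\frac12\sin(|\cJ|/8)$. Let $H$ be smooth, with $H=0$ on $(-\infty,s_*]$,
$H'>0$ on $(s_*,3)$, and $H=1$ on $[3,\infty)$. Let $\mathbf n$ be a smooth
probability density on $S^1$ that is positive exactly in the interior of $\cJ$.
Our multipliers, which are of Morawetz type, are
\[
X_\rho(x)=\int H(x\cdot\nu/\rho)\,\nu\,\mathbf n(\nu)\,d\nu .
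\]
The matrix $\nabla X_\rho$ is symmetric and nonnegative, and
$\nabla X_\rho\ge c\rho^{-1}I$ near $\cS_\rho$. In polar coordinates the angular
derivatives can be placed on $\nu\mathbf n(\nu)$. This gives
\[
|\nabla^nX_\rho|\lesssim(\rho+|x|)^{-n}\quad(n\le3),\qquad
|X_\rho-X_{\rho'}|\lesssim\rho'/|x|\quad(\rho\le\rho').
\]
By \eqref{order}, the support of $X_\rho$ is at distance at least $s_*\rho$ from
$a_1,\dots,a_i$. So \eqref{force} gives
\begin{equation}\label{smallforce}
\iint_{\operatorname{supp}X_\rho}\ff\lesssim\rho^{-1/2}M+o(M).
\end{equation}

2. For large $R\le T$ put $\ell=R^{2/3}$, $\rho=R^{5/6}$, and
\[
D(R)=\iint\chi_R\,\Pi_\ell:\nabla X_\rho .
\]
Let primes denote the values at $R'=2R\le T$. By \eqref{mono}, and then by
Proposition \ref{P.pos} with $Y=R(\chi_{R'}-\chi_R)\nabla X_\rho$,
\[
D(R)\le\iint\chi_R\,\Pi_{\ell'}:\nabla X_\rho+CR^{-c}M
\le\iint\chi_{R'}\,\Pi_{\ell'}:\nabla X_\rho+CR^{-c}M .
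\]
Apply \eqref{flux} to $\chi_{R'}(X_\rho-X_{\rho'})$. The term in which the
derivative falls on $\chi_{R'}$ is $O(M\rho/R)$. Hence
\[
D(R)\le D(2R)+CR^{-c}M+C(\Gamma MR/T)^{1/2}+C\iint\ff\,|X_\rho-X_{\rho'}| .
\]
We iterate until the radius lies in $(T/2,T]$. At that radius we apply
\eqref{flux} to $\chi_RX_\rho$ itself. By \eqref{hyp}, the term with
$\nabla\chi_R$ is then $O(\Gamma)$. Since $H$ is monotone, the differences
$|X_\rho-X_{\rho'}|$ sum to at most $1$, and they vanish outside the support of
the first field. With \eqref{smallforce} we conclude that
\begin{equation}\label{Dsmall}
D(R)\le CR^{-c}M+o(M),\qquad\text{uniformly in }R\le T .
\end{equation}

Now split $\chi_R\nabla X_\rho$ into dyadic pieces, at scales between $\rho$ and
$R$, and apply Proposition \ref{P.pos} to each. This gives
$D(R)\ge c\rho^{-1}\iint_{\cS_\rho}\cV_\ell-CR^{-c}M$. Also
\[
\cV_\ell(x)\gtrsim\ell^{-2}\int_{B_\ell(x)}|\xi-\xi_\ell(x)|^2
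\gtrsim\ell^{-2}\int_{B_{\ell/2}(x)}|\xi-\eta*\xi|^2 .
\]
So for every large fixed $\rho$,
\begin{equation}\label{shadow}
\limsup M^{-1}\iint_{\cS_\rho}|\xi-\eta*\xi|^2\lesssim\rho^{1-c}.
\end{equation}

3. Put $z=(\zeta/M)^{1/2}v_i$, $Z=(\zeta/M)^{1/2}Z_i$ and $q=z/V$. Then $z$ is
bounded in $L^2_tH^1(B_K)$ for each $K$, and $Z$ is bounded in $L^2_t$. By
\eqref{veq} and $T\le N^2$,
\begin{equation}\label{zeq}
S:=iz_t-\cL z-iZ\to0\qquad\text{in }L^2(\R\times B_K).
\end{equation}
For bounded $|x|\ge2$ we have $\psi=c_i(1+v_i/V)$, and $c_ie^{-i\theta}\to1$
uniformly. So the definition of $M$ and \eqref{shadow} give, for large fixed $R$,
\begin{gather}
\limsup\int\!\!\int_{2<|x|<R}\big(|\nabla q|^2+(\re q)^2\big)\,dx\,dt\lesssim R,\label{q1}\\
\limsup\int\!\!\int_{\cS_R}|\nabla q-\eta*\nabla q|^2\,dx\,dt\lesssim R^{1-c}.\label{q2}
\end{gather}

We claim that $z\to0$ in $L^2(\R\times B_K)$ for every $K$. Suppose this fails for
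some $K$, and pass to a subsequence. Regard $z$ as $\R^2$-valued and take the
Fourier transform in $t$. Let $e_k(\omega)$ and $e_k'(\omega)$ be the densities,
given by Plancherel's theorem, of the integrals in \eqref{q1} and \eqref{q2} with
$R=2^k$. If $k_1\to\infty$ slowly enough, the function
\[
|\hat Z|^2+\|\hat z\|^2_{H^1(B_3)}+k_1\|\hat S\|^2_{L^2(B_{k_1})}
+\sum_{k=2}^{k_1}k^{-2}\big(2^{-k}e_k+2^{-(1-c)k}e_k'\big)
\]
has bounded integral in $\omega$. So at some frequency $\omega\ge0$ it is at most
a fixed multiple of $\|\hat z(\omega)\|^2_{L^2(B_K)}$, and this norm is not zero.

Normalize the norm to be $1$. Then $\hat z(\omega)$ is bounded in $H^1_{loc}$. By
\eqref{zeq}, $\omega\hat z(\omega)$ is bounded in $H^{-1}_{loc}$. Thus the chosen
frequencies are bounded, and by Rellich's theorem a subsequence has a nonzero
limit. The real or the imaginary part of $e^{i\omega t}$ times this limit, taken
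in each of the two components, contradicts Lemma \ref{L.lin} below. This proves
the claim.

4. Let $\mathbf m$ be a weak limit of the matrix measures
$\int\nabla z\otimes\nabla z\,dt$. Test \eqref{zeq} with $2X\cdot\nabla z+z\dv X$,
where $X\in C_c^\infty$. The time derivative contributes nothing. By Step 3, all
other terms tend to zero except the one quadratic in $\nabla z$. Hence
$\dv\mathbf m=0$. Step 3 also gives $\eta*\nabla q\to0$, so \eqref{q2} implies
$\tr\mathbf m(\cS_R)\lesssim R^{1-c}$.

Let $\tilde X_K$ be defined like $X_K$, but with $H(\cdot+2)$ in place of $H$.
Then $\nabla\tilde X_K\ge0$, and $\nabla\tilde X_K\ge cK^{-1}I$ on $B_{K/2}$. For
this step only, take the density $\mathbf n$ supported in the middle quarter of
$\cJ$. Outside a compact set, $\tilde X_K$ is then supported in $\cS$. Therefore
\[
\int\chi_R\,\nabla\tilde X_K:d\mathbf m
=-\int(\tilde X_K\otimes\nabla\chi_R):d\mathbf m=O(R^{-c}).
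\]
Letting $R\to\infty$ gives $\mathbf m=0$ on $B_{K/2}$. So the $i$th vortex is
quiet. By downward induction all vortices are quiet, and
\begin{equation}\label{allquiet}
\int\zeta\mu^2\,dt+\iint\ff=o(M).
\end{equation}

5. Fix any vortex as origin. Let $R_0\to\infty$ with $R_0=o(T)$. We show that
\begin{equation}\label{dir}
\iint_{B_{R_0}}|\nabla\psi|^2=o(R_0M).
\end{equation}
For large fixed $K$, put $\ell=KR_0$, $\rho=K^3R_0$ and $R=\min(\ell^{3/2},T)$.
We claim that
\[
\iint\chi_R\,\Pi_\ell:\nabla\tilde X_\rho\le(CK^{-4}+o(1))M .
\]
If $R=T$, this follows from \eqref{flux} for $\chi_R\tilde X_\rho$ and from
\eqref{allquiet}, since the term with $\nabla\chi_R$ is $O(\Gamma)$. If
$R=\ell^{3/2}$, apply \eqref{flux} to $\chi_R(\tilde X_\rho-X_{R^{5/6}})$ and use
\eqref{Dsmall} and \eqref{allquiet}.

As in Step 2, Proposition \ref{P.pos} now gives
\[
\iint_{B_\ell}\cV_\ell\lesssim\rho\,(K^{-4}+o(1))M=(K^{-1}+o(1))R_0M .
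\]
For any function $q$, writing $q=(q-q_\ell(x))+q_\ell(x)$ and averaging over
$x\in B_\ell$ yields
\begin{equation}\label{var}
\int_{B_{R_0}}|q|^2\lesssim\int_{B_\ell}\big((|q|^2)_\ell-|q_\ell|^2\big)
+K^{-2}\int_{B_\ell}|q_\ell|^2 .
\end{equation}
For $q=\xi$ the last term contributes $O(K^{-1}R_0M)$. Since $K$ is arbitrary,
\eqref{dir} follows.

6. Keep $\ell=KR_0$. By \eqref{dir} at all fixed multiples of $R_0$, we have
$\|h_D\|_{1,\ell}=o(\ell M)$. Rewrite \eqref{null} as
\[
\cov\sigma\sigma=\cov\sigma{\theta_t+\sigma}+2\cov j{\nabla\theta}
-\partial_t\cov\sigma\theta-\Delta\cov\theta\theta-2\fg_0 .
\]
By \eqref{bern}, the first two terms on the right are at most
$C\bar h^{1/2}(\overline{h_D+g^2})^{1/2}$. Test with $\zeta\chi_\ell$, and use
\eqref{basic} together with $|\cov\sigma\theta|\lesssim\ell\bar h$ and
$\cov\theta\theta\lesssim\ell^2\,\overline{h_D}$. We get
$\iint_{B_\ell}\cov\sigma\sigma=o(\ell M)$. By \eqref{var} and \eqref{dir},
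$\iint_{B_{R_0}}h=o(R_0M)$.

The same conclusion holds for bounded $R_0$, because the vortices are quiet. It
holds when $R_0/T$ is bounded below, because $\iint h\lesssim\Gamma T$. With
\eqref{allquiet} this gives $M=o(M)$, which is absurd.
\end{proof}

The lemma used in Step 3 says that no linear wave avoids a sector of aperture
larger than $\pi$. Constants in it may depend on $\omega$ and $z$.

\begin{lemma}\label{L.lin}
Let $\omega\ge0$. Let $z(x,t)$ and $Z(t)\in\cZ$ be linear combinations of
$\cos\omega t$ and $\sin\omega t$, with $z(t)\in H^1_{loc}(\R^2)$ and
\[
iz_t-\cL z=iZ,\qquad \int\chi\,z\cdot Z'\,dx=0\quad\text{for all }Z'\in\cZ .
\]
Let $\cS$ be a sector of aperture larger than $\pi$. Suppose that $q=z/V$
satisfies, for all $t$ and as $R=2^k\to\infty$,
\[
\int_{2<|x|<R}\big(|\nabla q|^2+(\re q)^2\big)=O(R\log^2R),\qquad
\int_{\cS_R}|\nabla q-\eta*\nabla q|^2=o(R).
\]
Then $z=0$.
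\end{lemma}

\begin{proof}
1. It suffices to show that $z(t)\in\cZ$. If $\omega>0$, subtract from $z$ the
primitive of $Z$ of mean zero. This preserves the two bounds, so we may assume
$Z=0$.

If $\omega=0$, write $Z=c_0\,iV+\mathbf c\cdot\nabla V$. The function
$\cL(\chi_RV)$ is a bounded real multiple of $V$. Testing with $\chi_RV$ therefore
gives $|c_0|R^2\lesssim R^{3/2}\log R$, so $c_0=0$. Next,
$\cL(\chi_R\partial_kV)=O(R^{-3})$, and $\int_{B_{2R}}|z|\lesssim R^{5/2}\log R$
by the Poincar\'e inequality. Since $\int JV=\pi$, testing with
$\chi_R\partial_kV$ gives $\mathbf c=0$. Thus $Z=0$ in this case too.

By elliptic regularity $z$ is smooth. Write
\[
z=e^{i\vartheta}\big(\re(\Phi_1e^{i\omega t})+i\re(i\Phi_2e^{i\omega t})\big)
\]
with complex $\Phi_1(x),\Phi_2(x)$, taking $\Phi_1$ and $i\Phi_2$ real if
$\omega=0$. The coefficient $\Phi(r)=r^{-1/2}y(r)$ of $e^{in\vartheta}$ in
$(\Phi_1,\Phi_2)$ solves the real system
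\begin{equation}\label{modes}
y''=\Big(\frac{n^2-\frac14}{r^2}+P_n\Big)y,\qquad
P_n=\begin{pmatrix}r^{-2}+3f^2-1&-\Omega\\-\Omega&r^{-2}+f^2-1\end{pmatrix},\qquad
\Omega=\omega+\frac{2n}{r^2}.
\end{equation}

2. Let $\omega=0$. Each coefficient is $O(r^{1/2}\log r)$. The first equation then
gives $\Phi_1=O(r^{-3/2}\log r)$. The second becomes
\[
\Phi_2''+r^{-1}\Phi_2'-n^2r^{-2}\Phi_2=O(r^{-7/2}\log r).
\]
For $n\ne0$ the growth bound excludes $r^{|n|}$, so $\Phi_2=O(r^{-1})$ and
$\Phi_2'=O(r^{-2})$. For $n=0$, regularity at the origin makes $\Phi_2$ a multiple
of $f$. Apart from a multiple of $iV$, each angular component of $z$ thus lies in
the kernel described in (K4). Hence $z\in\cZ$.

3. From now on $\omega>0$. The limit of $P_n$ as $r\to\infty$ has eigenvalues
$1\pm\sqrt{1+\omega^2}$. Call the negative one $-\kappa^2$, and let $\mathbf e$ be
a unit eigenvector for it. Its first component is not zero. The components of the
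other eigenvector have opposite signs. By Levinson's theorem, \eqref{modes} has a
basis consisting of one exponentially growing, one exponentially decaying, and two
oscillating solutions.

We show that the decaying solution is not regular at the origin. Choose its sign
so that $\varphi_1=\Phi_1/f$ and $\varphi_2=-\Phi_2/f$ are positive near infinity.
They satisfy
\[
(rf^2\varphi_1')'=rf^2\big((n^2r^{-2}+2f^2)\varphi_1+\Omega\varphi_2\big),\qquad
(rf^2\varphi_2')'=rf^2\big(n^2r^{-2}\varphi_2+\Omega\varphi_1\big).
\]
Integrating inward, we see that both stay positive on the half line
$\{\Omega>0\}$. Elsewhere $|\Omega|\le2|n|r^{-2}$. So
\[
-2\Omega\Phi_1\Phi_2\ge-4|n|r^{-2}|\Phi_1\Phi_2|
\]
for all $r$, strictly for large $r$. If the solution were regular, we would have
\[
\int_0^\infty\big(|\Phi'|^2+\Phi\cdot(n^2r^{-2}+P_n)\Phi\big)\,r\,dr=0 .
\]
The same form, with $\omega$ replaced by $0$ and $n$ by $|n|$, would then be
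negative at $(|\Phi_1|,|\Phi_2|)$. That form is the quadratic form of $\cL$ on one
angular component, and this contradicts (K4).

The regular solutions form a two-dimensional space on which the Wronskian
vanishes. Those without exponential growth form a nonzero subspace. By what we
just proved, they are determined by their oscillating parts. The two oscillating
solutions have nonzero Wronskian, so this subspace is a line. It is spanned by a
real solution
\begin{equation}\label{asym}
y^n=\mathbf e\cos(\kappa r-n\pi/2+\delta_n)+o(1)\qquad(r\to\infty).
\end{equation}

4. We claim that $\sin(\delta_{n+1}-\delta_n)\to0$ as $|n|\to\infty$. Let $|n|$ be
large and $y=y^n$. Following Kato \cite{Ka}, put $\mathsf K=|y'|^2-y\cdot y''$.
Since $|P_n'|\lesssim|n|r^{-3}$, we have $\mathsf K'\ge n^2r^{-3}|y|^2$. Also
$\mathsf K(0)=0$ and $\mathsf K(\infty)=\kappa^2$. Hence
\begin{equation}\label{kato}
\int_0^\infty r^{-3}|y|^2\,dr\le\kappa^2n^{-2}.
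\end{equation}
For $r\le1$ we have $y\cdot y''\ge0$. Therefore
$\frac12(|y|^2)''=2|y'|^2-\mathsf K\ge|y'|^2-\kappa^2\mathbf 1_{\{r\ge1\}}$.
Testing with $r^{-1}\chi_{2n^4}$ and using \eqref{kato} gives
\begin{equation}\label{kato2}
\int_0^{2n^4}r^{-1}|y'|^2\,dr\lesssim\log|n| .
\end{equation}
On $r\ge Cn^2$, the system \eqref{modes} is a small integrable perturbation, of
size $O(n^2r^{-2})$, of its limit. By \eqref{kato}, the decaying part of $y$ is
polynomially bounded in $n$ at $r\sim Cn^2$. Variation of constants now shows that
for $r\ge n^4$ the error in \eqref{asym} and its derivative are $O(n^2/r)$.

Let $\tilde y=y^{n+1}$, let $D_\pm=\partial_r\pm(n+\frac12)/r$, and put
$\mathsf G=D_-y\cdot D_+\tilde y-y\cdot P_n\tilde y$. Since $D_+D_-y=P_ny$ and
$D_-D_+\tilde y=P_{n+1}\tilde y$,
\[
\mathsf G'=D_-y\cdot(P_{n+1}-P_n)\tilde y-y\cdot P_n'\tilde y
=O\big(r^{-2}|y'||\tilde y|+|n|r^{-3}|y||\tilde y|\big).
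\]
By \eqref{kato}, \eqref{kato2} and the asymptotics for $r\ge2n^4$, we get
$\int|\mathsf G'|\lesssim|n|^{-1}\log^{1/2}|n|$. But $\mathsf G(0)=0$ and
$\mathsf G(\infty)=\kappa^2\sin(\delta_{n+1}-\delta_n)$. This proves the claim.

5. By Step 3, $(\Phi_1,\Phi_2)=\sum b_nr^{-1/2}y^ne^{in\vartheta}$. The growth
bound at $R\sim n^4$ gives $|b_n|\lesssim\log(2+|n|)$. So
\[
F_\pm=\sum_nb_ne^{\pm i(\delta_n-n\pi/2)}e^{in\vartheta}
\]
are distributions on the circle. Let $\varphi(\vartheta)$ be smooth and supported
in the open arc of $\cS$, and let $\chi^0\in C_c^\infty(1,2)$ have integral one.
Pair $\nabla(\Phi_1/f)-\eta*\nabla(\Phi_1/f)$ with
\[
R^{-1}r^{-1/2}e^{\mp i\kappa r}\varphi(\vartheta)\chi^0(r/R)\,x/r .
\]
By the hypothesis on $\cS_R$, the result tends to zero. Now move the gradient and
the convolution onto the test field. To leading order they multiply its amplitude
by $\pm i\kappa(1-\hat\eta(\kappa))\ne0$, with a relative error $O(1/R)$. The modes
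with $|n|>R^{1/4}$ are negligible, because $\varphi$ is smooth. For the others we
use \eqref{asym} with the error bound of Step 4. The limit is a nonzero multiple
of the pairing of $F_\pm$ with $\varphi$. So $F_+$ and $F_-$ are supported in one
closed arc of length less than $\pi$.

6. We finish with a compactness argument in the style of \cite{BLR}. Let
$\mathbf S$ be the unitary Fourier multiplier $e^{2i\delta_n}$. Then
$F_+=\mathbf S(F_-(\cdot+\pi))$. Suppose $F_-\ne0$, and mollify $F_-(\cdot+\pi)$
slightly. We get a smooth function $F\ne0$ such that $F$ and $\mathbf SF$ have
disjoint supports. The derivatives of $F$ span a space of infinite dimension,
since $F$ is not analytic. Let $\varphi$ be continuous, equal to $1$ on the support
of $\mathbf SF$ and to $0$ on that of $F$. On this space the commutator
$[\varphi,\mathbf S]$ equals $\mathbf S$, so it is an isometry in $L^2$.

On the other hand, Step 4 shows that $[e^{i\vartheta},\mathbf S]$ is compact. By
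approximation with trigonometric polynomials, so is $[\varphi,\mathbf S]$. This is
a contradiction. Hence all $b_n$ vanish.
\end{proof}

\section{Vortex paths and dynamics}

We now state the main result. The case $\varphi_0=s_0=0$ is the hypothesis
\eqref{excess}.

\begin{theorem}\label{T.main}
For every $m$ there is $\gamma_0>0$ with the following property. Suppose that
$\phi^\e$ satisfies \eqref{jac}, and that for some real
$\varphi_0,s_0\in C_c^\infty(\R^2)$
\[
\limsup_{\e\to0}\Big(I^\e\big[\phi^\e e^{-i\varphi_0}(1+\e s_0)^{-1/2}\big]
-W_\e(\alpha)\Big)\le\gamma_0 .
\]
Let $u^\e$ solve $GLS_\e$. Let $b$ be the solution of \eqref{ode} with
$b(0)=\alpha$, and let $[0,T_1)$ be its maximal interval of existence. Then
\begin{enumerate}
\item[(i)] $Ju^\e(t)\to\pi\sum d_i\delta_{b_i(t)}$ as distributions, for every
$t\in[0,T_1)$.
\end{enumerate}
Moreover, for every $T_0<T_1$ there is a constant $C$ such that, for all small
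$\e$, there are $C^1$ paths $a_i^\e:[0,T_0]\to\R^2$ with $a^\e(0)\to\alpha$ and
the following properties.
\begin{enumerate}
\item[(ii)] If $b^\e$ solves \eqref{ode} with $b^\e(0)=a^\e(0)$, then
\[
\sup_{0\le t\le T_0}|a^\e(t)-b^\e(t)|\le C\e|\log\e|^{1/2}.
\]
\item[(iii)] Let $U^\e=\prod V_j((\cdot-a_j^\e)/\e)$. For every $i$ and every
$r\ge\e$,
\begin{gather*}
\int_0^{T_0}\int_{B_r(a_i^\e)\setminus\bigcup_jB_{2\e}(a_j^\e)}
E^\e(u^\e/U^\e)\,dx\,dt\le C\e r,\\
\int_0^{T_0}\min_{|c|=1}\|u^\e(a_i^\e+\e\,\cdot,t)-cV_i\|^2_{H^1(B_3)}\,dt\le C\e^2 .
\end{gather*}
\end{enumerate}
\end{theorem}

\begin{remark}
Part (iii) replaces the strong convergence away from the vortices in
\cite[Theorem 4]{CJ}. Under \eqref{excess} that convergence cannot be asserted at
every time, since it may fail at $t=0$.
\end{remark}

\begin{proof}
Constants may now depend on the data and on $T_0$, but not on $\e$. We choose
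$\delta=\delta(m)$ much smaller than $\delta_0$, and put
$\gamma_0=\frac12\gamma_1(m,\delta)$.

1. We first remove the smooth sound. Let $(\varphi,s)$ solve
$\e\varphi_t=s$, $\e s_t=2\Delta\varphi$, with data $(\varphi_0,s_0)$. The
Sobolev norms of $(\nabla\varphi,s)$ are bounded, and the dispersive estimate for
the wave equation gives $\|\nabla^2\varphi(t)\|_\infty\le C(1+|t|/\e)^{-1/2}$. Put
\[
\tilde u^\e=u^\e e^{-i\varphi}(1+\e s)^{-1/2},\qquad s^\e=(|u^\e|^2-1)/\e .
\]
Since $I^\e[u^\e]=O(|\log\e|)$, we have, uniformly in $t$, that
$J\tilde u^\e-Ju^\e\to0$ as distributions and that
\[
I^\e[\tilde u^\e]=I^\e[u^\e]+\int\big(\tfrac12|\nabla\varphi|^2+\tfrac14s^2\big)
-\int\big(\nabla\varphi\cdot j(u^\e)+\tfrac12ss^\e\big)+o(1).
\]
The first two terms on the right are conserved. By \eqref{massmom}, the time
derivative of the last integral is
\[
-\int\Big(2\nabla^2\varphi:(\nabla u^\e\otimes\nabla u^\e)
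+\tfrac12(s^\e)^2\Delta\varphi-\tfrac\e2s^\e\Delta^2\varphi\Big)dx .
\]
Its integral over a bounded time interval is $O(\e^{1/2}|\log\e|)$. So on bounded
intervals
\begin{equation}\label{tilde}
I^\e[\tilde u^\e(t)]\le W_\e(\alpha)+\gamma_0+o(1).
\end{equation}

2. Suppose that (i) holds at some $t_0\in[0,T_0]$. Recall that
$W(b(t_0))=W(\alpha)$. There are at most $m(m-1)$ directions orthogonal to a
difference $b_i(t_0)-b_j(t_0)$. So some arc $\cJ$ of length $\pi/m^2$ stays at a
distance $\pi/(2m^2)$ from all of them. Fix $r>0$, independent of $t_0$ and much
smaller than the distances between the $b_i$. If $r$ is small, every configuration
$a$ with $|a-b(t_0)|\le r$ satisfies \eqref{order}, after one relabelling, and
$|W(a)-W(\alpha)|\le\gamma_0$.

Consider the largest interval around $t_0$ on which $\tilde u^\e(\e\,\cdot,t)$ has
parameters with $\cD\le2\delta$ and $|\e a-b(t_0)|\le r$. For small $\e$ it
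contains $t_0$, by Theorem \ref{T.struct}. On this interval the energy of $u^\e$
is bounded outside the discs $B_{2r}(b_i(t_0))$. As in \cite{CJ}, apply
\eqref{jacev} with test functions that are linear on these discs. With
\eqref{jacest} we get
\[
|\e a-b(t_0)|\le C|t-t_0|+o(1).
\]
Put $t_1=r/(2C)$. Along any sequence of times in the interval with
$|t-t_0|\le t_1$, the Jacobians have a subsequence converging to a configuration
within $r/2$ of $b(t_0)$. By \eqref{tilde}, the limiting excess relative to that
configuration is at most $2\gamma_0$. Theorem \ref{T.struct} then gives parameters
with $\cD\le\delta$. By continuity, the interval contains $[t_0-t_1,t_0+t_1]$ for
small $\e$.

3. Put $u(x,t)=u^\e(\e x,t_0-\e^2t)$, $T=t_1/\e^2$ and
$N=\min_{i\ne j}|b_i(t_0)-b_j(t_0)|/(2\e)$. After decreasing $t_1$, independently
of $t_0$, we have $T\le N^2$. In these variables the factor
$e^{i\varphi}(1+\e s)^{1/2}$ has energy density $O(\e^2)$ and bounded total energy.
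Hence $u$ has continuous adapted parameters, and they satisfy \eqref{hyp} for small
$\e$, with $\Gamma$ independent of $\e$. Theorem \ref{T.decay} gives $M\le C$. With
$a^\e=\e a$, this is (iii) on the interval $|t-t_0|\le t_1/2$.

4. We derive the equation of motion. We use fixed rescaled coordinates with origin
at $b_i(t_0)/\e$, and we restrict to $|t|\le T/2$. Let
$\phi(x)=x_l\,\chi_{N/4}(x)$, with $l=1$ or $2$. On the support of
$\nabla^2\phi$ we have $r_*\sim N$, and
\[
\nabla u\otimes\nabla u=A\otimes A+A\otimes j+j\otimes A
+\cO(h+N^{-2}h^{1/2}+N^{-4}).
\]
Insert this in \eqref{jacev}. Since $M\le C$ and $|\nabla^2\phi|\le C/N$, the
remainder contributes $O(1)$ over any time interval. The tensor
$A\otimes A-\frac12|A|^2I$ is divergence free outside the cores. Integrating by
parts as in \cite[Lemma 1]{CJ} gives
\[
\int\nabla\nabla^\perp\phi:(A\otimes A)=\pi d_i\,\nabla\phi(a_i)\cdot\cK_i(a).
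\]

The remaining term has the form $\int Y\cdot j$. Here $Y$ is supported in $B_N$
and smooth at scale $N$, with $|Y|\le CN^{-2}$ and $|Y_t|\le C\mu N^{-3}$. Let
$\Psi=\chi_{N^2}\Delta^{-1}\dv Y$. Then
\[
|\Psi|\le\frac C{N+|x|},\qquad |\nabla\Psi|\le\frac C{(N+|x|)^2},\qquad
|\Psi_t|\le\frac{C\mu}{N(N+|x|)} .
\]
By \eqref{pdef}, $\int Y\cdot j=\int\nabla\Psi\cdot j+O(N^{-2})$. The proof of
\eqref{cont} applies in the fixed frame and does not use $M\ge\Gamma$. So
\[
\int\nabla\Psi\cdot j=\frac12\frac d{dt}\int\Psi\sigma-\frac12\int\Psi_t\sigma
-\int\nabla\Psi\cdot\tj .
\]
We have $\|\sigma\|_{L^2}\le C$, $\|\Psi\|_{L^2}\le C(\log N)^{1/2}$ and
$\int\mu\,dt\le CN$. The time integral of the last term is at most
$CT^{1/2}\sum R^{-1}(\log R)^{1/2}$, the sum being over dyadic $R\ge N$. So each of
the three terms has time integral $O((\log N)^{1/2})$. The error in \eqref{jacest}
has the same size.

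Returning to the original variables, we have proved that
\begin{equation}\label{final}
a^\e_i(t)-a^\e_i(t_0)=\int_{t_0}^t\cK_i(a^\e(t'))\,dt'+O(\e|\log\e|^{1/2}),
\qquad |t-t_0|\le t_1/2 .
\end{equation}

5. By Gronwall's inequality, $a^\e\to b$ on this interval. Then \eqref{jacest}
gives (i) there. We start from $t_0=0$ and reach $T_0$ in finitely many steps. The
paths agree on overlapping intervals, because adapted parameters are locally unique.
Summing over the steps gives (iii), and gives \eqref{final} on $[0,T_0]$ with
$t_0=0$. One more application of Gronwall's inequality gives (ii).
\end{proof}

\end{document}
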